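\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Qb}{\overline{\Q}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\Df}{D_{\mathrm{fin}}}
\newcommand{\an}{\mathrm{an}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\dv}{div}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\title{A unit theorem for noncongruence modular curves}
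\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a curve over $\Qb$ with a non-constant map to the $j$-line, for instance the modular curve of a noncongruence subgroup, and let $X_M$ be obtained from $X$ by adding a full level $M$ structure. We show that the functions on all the curves $X_M$ whose zeros and poles lie above a fixed finite set are generated by the classical modular units and finitely many further functions. This determines the rank of the cuspidal group of $X_M$ up to a bounded error. It also implies that, up to a finite dimensional space, the weight $2$ Eisenstein series with rational constant terms and algebraic Fourier coefficients in a noncongruence tower are congruence forms. The proof gives a lower bound for N\'eron--Tate heights which is uniform in $M$.
\end{abstract}

\maketitle

\section{Introduction}

The theorem of Manin and Drinfeld \cite{manin,drinfeld} states that on the modular curve of a congruence subgroup every divisor of degree $0$ supported at the cusps is torsion in the Jacobian. Equivalently, the group of modular units, which was studied in depth by Kubert and Lang \cite{kubertlang}, has the largest possible rank. It is an old problem to decide how much of this remains true for an arbitrary subgroup $\Gamma$ of finite index in $\SL_2(\Z)$, that is, to determine its modular units and the rank of its cuspidal group. Rohrlich \cite{rohrlich} showed that the cuspidal groups of the Fermat curves are finite, and further families with this property are given in \cite{huang}. In general the cuspidal group is infinite, since by Belyi's theorem any finite set of algebraic points on a curve can be made part of the cusps. Criteria for a cuspidal divisor to be torsion were found by Scholl \cite{scholl}, Murty and Ramakrishnan \cite{murty}, Burrin \cite{burrin}, and Banerjee and Merel \cite{banerjeemerel}. They involve coefficients or periods of Eisenstein series, which are hard to evaluate and are expected to be transcendental in general, see the introduction of \cite{banerjeemerel}. As far as we know, the rank has been determined only for special families of groups.

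In this paper we solve the problem up to a finitely generated group, for every $\Gamma$ and simultaneously for all the groups $\Gamma\cap\Gamma(M)$. The method also allows the covering of the $j$-line to be ramified anywhere, and the cusps to be replaced by the points above any finite set of algebraic $j$-invariants. We now state the results.

\subsection{A unit theorem}
Let $K_M$ be the field of modular functions for $\Gamma(M)$ with algebraic Fourier coefficients, which is the function field of $X(M)$ over $\Qb$, and put $K=\bigcup_M K_M$. Let $F$ be a finite extension of $K_1=\Qb(j)$, embedded into the field of Puiseux series in $q=e^{2\pi iz}$ over $\Qb$. We write $X_M$ for the smooth projective curve with function field $F_M=FK_M$, and we call the poles of $j$ on $X_M$ its cusps.

Fix a finite set $S\subset\PP^1(\Qb)$ containing $\infty$, and let $S_M$ be its preimage in $X_M$. Let $U_S(FK)$ be the group of all non-zero functions on the curves $X_M$, $M\geq 1$, whose divisor is supported on $S_M$. It contains the group $U(K)$ of classical modular units, that is, of those elements of $K^\times$ which have no zeros or poles on the upper half-plane $\HH$. The group $U(K)/\Qb^\times$ has infinite rank.

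\begin{Theorem}\label{unit theorem}
For every $F$ and every $S$, the group $U_S(FK)/U(K)$ is finitely generated.
\end{Theorem}

\begin{Corollary}\label{rank corollary}
The divisors of degree $0$ supported on $S_M$ generate a subgroup of the Jacobian of $X_M$ of rank
\[
\#S_M-c_M-r_M,
\]
where $c_M$ is the number of cusps of the congruence modular curve with function field $F_M\cap K$, and $r_M\geq 0$ is bounded independently of $M$.
\end{Corollary}

\begin{Remark}
\begin{enumerate}
\item The finitely generated group cannot be dispensed with. For the Fermat curve of prime degree $n\geq 5$ and $S=\{\infty\}$ it has rank at least $3n-3$, by Rohrlich's theorem.
\item We do not compute this group. In particular, the theorem does not decide whether the cuspidal group of one given curve is finite.
\end{enumerate}
\end{Remark}

\subsection{A lower bound for N\'eron--Tate heights}
Theorem~\ref{unit theorem} follows from a quantitative statement. For a divisor $D=\sum_x n_x[x]$ on $X_M$ with real coefficients we put
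\[
\|D\|^2=\sum_x \frac{n_x^2}{e_x},
\]
where $e_x$ is the ramification index of $j$ at $x$. We write $D=D_\infty+\Df$, where $D_\infty$ is the part supported at the cusps. If $D$ has degree $0$, we let $\hat h(D)$ be its absolute N\'eron--Tate height with respect to twice the theta divisor.

\begin{Theorem}\label{height theorem}
There are a positive integer $M_0$ and a constant $c>0$, depending only on $F$ and $S$, with the following property. Let $M$ be a multiple of $M_0$ and let $D$ be a real divisor supported on $S_M$. Suppose that the push-forward of $D$ to $X_{M_0}$ and the push-forward of $D_\infty$ to $X(M)$ both vanish. Then
\[
\hat h(D)\geq c\,\|D\|^2 .
\]
\end{Theorem}

We decompose $\hat h(D)$ into local heights, as Gross and Zagier \cite{grosszagier} did for Heegner points and K\"uhn \cite{kuehn} did for cusps. Since we know almost nothing about the reduction of $X_M$, the local heights are estimated by variational arguments. Each of them contains a non-negative term which records which cusps are connected to each other above the disc $|q|<1$. The unbounded denominators theorem of Calegari, Dimitrov and Tang \cite{cdt} implies that the sum of these terms is positive definite in $D_\infty$. The main work is to show that the remaining cuspidal terms become small as the level grows. The points of $\Df$ are controlled by the ramification of $X(M)$ at a prime dividing $M$.

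\subsection{Noncongruence subgroups and their Eisenstein series}
Let $\Gamma\subset\SL_2(\Z)$ be a subgroup of finite index containing $-1$. Put $\Gamma_M=\Gamma\cap\pm\Gamma(M)$, and let $\Gamma^c$ be the smallest congruence subgroup containing $\Gamma$.

\begin{Corollary}\label{noncongruence corollary}
\begin{enumerate}
\item As $M$ runs through the common multiples of the cusp widths of $\Gamma$, the cuspidal group of $\Gamma_M$ has rank
\[
\bigl([\Gamma^c:\Gamma]-1\bigr)\cdot\#\{\text{cusps of }X(M)\}+O(1).
\]
\item Consider the $\Q$-vector space of all holomorphic Eisenstein series of weight $2$ for the groups $\Gamma_M$, $M\geq1$, which have rational constant terms at all cusps and algebraic Fourier coefficients. The Eisenstein series for congruence subgroups form a subspace of finite codimension in it.
\end{enumerate}
\end{Corollary}

In Section~\ref{section new} we normalize the tower and prove two lemmas on functions of large level. In Section~\ref{section local heights} we recall the local decomposition of heights and derive the positivity statement from \cite{cdt}. Section~\ref{section monodromy} contains the facts on $p$-adic monodromy that we need. Theorem~\ref{height theorem} is proved in Section~\ref{section height proof}, and Theorem~\ref{unit theorem} and the corollaries are deduced in Section~\ref{section unit proof}.

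\section{New vectors in the congruence tower}\label{section new}

Both $\hat h(D)$ and $\|D\|^2$ are multiplied by the degree when $D$ is pulled back along a finite map. Let $F'$ be the normal closure of $F$ over $\Q(j)$. Choose $N\geq3$ such that $F'\cap K\subset K_N$ and all ramification indices of $F'$ above $j=\infty$ divide $N$. For multiples $M$ of $N$ the degrees $[FK_M:K_M]$ and $[F'K_M:K_M]$ do not depend on $M$. Hence, if $N\mid M_0$, the hypotheses of Theorem~\ref{height theorem} are preserved under pull-back to $F'K_M$. In both theorems we may therefore replace $F$ by $F'K_N$, and we may assume that $S$ is stable under $\Gal(\Qb/\Q)$. We do so from now on, and we let $M$ denote a multiple of $N$. Constants may depend on $F$ and $S$, but never on $M$.

We now have $F\cap K=K_N$ and
\[
\Gal(FK/K_N)=A\times\cG(N),\qquad \cG(M)=\ker\bigl(\SL_2(\hat\Z)\to\SL_2(\Z/M\Z)\bigr),
\]
where $A=\Gal(F/K_N)$ is finite, of order $d$, say. The curve $X_M$ is the fibre product of $X_N$ and $X(M)$ over $X(N)$. The map $X_M\to X(M)$ is Galois with group $A$ and is unramified at the cusps, so $e_x=M$ for every cusp $x$. The map $X_M\to X_N$ is unramified away from the cusps. We put $G_M=\Gal(F_M/\Qb(j))$.

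For a prime power $\ell^k>N$ let
\[
H(\ell^k)=\ker\bigl(\SL_2(\Z_\ell)\to\SL_2(\Z/\ell^{k-1}\Z)\bigr)\subset\cG(N).
\]
This is a normal subgroup of $\Gal(FK/\Q(j))$. We call a divisor, a function, or any vector in a smooth representation \emph{$\ell^k$-new} if its average over $H(\ell^k)$ vanishes. A new divisor has degree $0$.

By a line we mean a direct summand $\lambda\subset\Z_\ell^2$ of rank one. Let $U_\lambda\subset\SL_2(\Z_\ell)$ be its pointwise stabilizer, and let $U_\lambda^{m}$ be the subgroup of index $\ell^m$ in $U_\lambda$.

\begin{Lemma}\label{mixing}
Let $\lambda,\lambda'$ be lines which are distinct modulo $\ell^a$, and suppose that $U^m_\lambda,U^m_{\lambda'}\subset\cG(N)$. Let $P,P'$ be the operators which average over these groups, acting on the $\ell^k$-new vectors of a smooth unitary representation of $\cG(N)$.
\begin{enumerate}
\item For fixed $\ell,a,m$ we have $\|PP'\|\to0$ as $k\to\infty$, uniformly in the lines and in the representation.
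\item If $\ell\nmid N$, $a=1$ and $m=0$, then $\|PP'\|^2\leq 2/\ell$.
\end{enumerate}
\end{Lemma}

\begin{proof}
We have $\|PP'\|^2=\|PP'P\|$, and $PP'P$ is the action of the image $\nu$ of the Haar measure of $U_\lambda^m\times U_{\lambda'}^m\times U_\lambda^m$ under multiplication. In a basis of $\Q_\ell^2$ consisting of generators of $\lambda$ and $\lambda'$, this map is
\[
\begin{pmatrix}1&x\\0&1\end{pmatrix}
\begin{pmatrix}1&0\\y&1\end{pmatrix}
\begin{pmatrix}1&z\\0&1\end{pmatrix}
=\begin{pmatrix}1+xy&*\\y&1+yz\end{pmatrix}.
\]
It is an open embedding on $y\neq0$, so $\nu$ is absolutely continuous. Hence the difference between $\nu$ and its average over $H(\ell^k)$ tends to $0$ in total variation. The averaged measure annihilates new vectors, and the pairs $(\lambda,\lambda')$ fall into finitely many $\GL_2(\Z_\ell)$-orbits. This proves (1).

In case (2), the restriction of $\nu$ to the set where $y$ is a unit is a multiple of the Haar measure of $\SL_2(\Z_\ell)$. This set has mass $1-1/\ell$ for $\nu$ and $\ell/(\ell+1)$ for the Haar measure. Thus the two measures differ by at most $\frac{1}{\ell(\ell+1)}+\frac1\ell+\frac1{\ell+1}=\frac2\ell$ in total variation.
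\end{proof}

We equip $X_M(\C)$ with the pull-back $\mu$ of the hyperbolic measure, and we write $(\cdot,\cdot)$ for the $L^2$ inner product and $\|\nabla\phi\|^2$ for the Dirichlet integral. That a spectral gap in a normal tower persists after a finite base change is a known principle, compare \cite{abertelek}. We include a direct proof of the form that we need.

\begin{Lemma}\label{gap}
There is a constant $C$ such that $\|\phi\|\leq C\|\nabla\phi\|$ for every smooth $\ell^k$-new function $\phi:X_M(\C)\to\R$, provided that $\ell^k$ is sufficiently large.
\end{Lemma}

\begin{proof}
In this proof we divide all integrals by the volume, so that the norms are compatible with pull-back. If the lemma fails, there are $\ell_i^{k_i}$-new functions $\phi_i$ with $\ell_i^{k_i}\to\infty$, $\|\phi_i\|=1$ and $\|\nabla\phi_i\|\to0$. A function on $X_M$ is invariant under $H(\ell^k)$ once $\ell^k>M$. After passing to a subsequence, the $\phi_i$ are therefore orthonormal.

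For a function $\phi$ on $X_M$ put $\phi^*=\bigl(\frac1d\sum_{a\in A}(a\phi)^2\bigr)^{1/2}$. This is a function on $X(M)$ with $\|\phi^*\|=\|\phi\|$ and $\|\nabla\phi^*\|\leq\|\nabla\phi\|$. By Selberg's theorem \cite{selberg}, the non-zero spectrum of $\Gamma(M)\backslash\HH$ lies in $[3/16,\infty)$. So $\phi^*$ differs from its mean by $O(\|\nabla\phi\|)$ in $L^2$, and $(\phi^*)^2$ differs from the constant $\|\phi\|^2$ by $O(\|\phi\|\|\nabla\phi\|)$ in $L^1$. Applying this to $\phi_r\pm\phi_s$, we see that the $L^1$-distance from the matrix
\[
\Bigl(\frac1d\sum_{a\in A}(a\phi_r)(a\phi_s)\Bigr)_{i\leq r,s\leq i+d}
\]
to the identity tends to $0$ as $i\to\infty$. But at every point it is the Gram matrix of $d+1$ vectors in $\R^d$, hence singular. This is a contradiction.
\end{proof}

\section{Local heights and unbounded denominators}\label{section local heights}

By a place $v\mid p$ we mean an absolute value on $\Qb$ extending $|\cdot|_p$, where $p\leq\infty$. We write $\C_v$ for the completion and $X_M^\an$ for the associated Riemann surface or Berkovich curve. For harmonic functions on Berkovich curves we refer to \cite{thuillier,bpr}. All such functions used below are piecewise affine on a skeleton and factor through the retraction onto it. If a quantity with subscript $v$ is locally constant in $v$, then the subscript $p$ denotes its mean with respect to the Galois invariant probability measure on the places above $p$. The group $\Gal(FK/\Q(j))$ permutes these places transitively, and it preserves $S_M$, the norm $\|\cdot\|$ and the property of being new. Therefore the constants in our local estimates can be chosen uniformly in $v\mid p$.

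At $x\in S_M$ we use a local parameter $t_x$ such that $t_x^{e_x}$ equals $j-j(x)$, or $1/j$ if $x$ is a cusp. Let $D=\sum n_x[x]$ be a real divisor of degree $0$ on $S_M$. Up to an additive constant there is a unique harmonic function $f$ on $X_M^\an\setminus S_M$ such that
\[
f=-n_x\log|t_x|_v+b_x+o(1)
\]
near every $x\in S_M$, with some $b_x\in\R$. We call $f$ the potential of $D$, and we put
\[
h_v(D)=-\sum_x n_xb_x .
\]
This is N\'eron's local height of $D$ with respect to the parameters $t_x$. We have $h_p(D)=0$ for almost all $p$, and
\begin{equation}\label{neron}
\hat h(D)=\sum_{p\leq\infty}h_p(D),
\end{equation}
see \cite{grossheights}, Sections 2--5, and \cite{zhang} for the description in terms of graphs. For $D=\dv(u)$ we have $f=-\log|u|_v$, and \eqref{neron} is just the product formula for the leading coefficients of $u$.

Let $c_0$ be a cusp of $X(M)$. The Tate curve defines a map from the open unit disc with coordinate $t=q^{1/M}$ to $X(M)^\an$ which sends $0$ to $c_0$. For finite $v$ these maps identify the set $|j|_v>1$ with a disjoint union of discs. For $v\mid\infty$ they are induced by the uniformization $\HH\to X(M)(\C)$. Let $Z(c_0)$ be the pull-back of $X_M\to X(M)$ to the disc. It is a possibly ramified and disconnected Galois covering with group $A$, and its fibre above $0$ consists of the $d$ cusps of $X_M$ above $c_0$.

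For such a cusp $c$ let $g_c$ be the Green function of $Z(c_0)$ with pole $c$. Thus $g_c$ is harmonic away from $c$, it tends to $0$ as $|t|\to1$, and $g_c+\log|t|$ is bounded near $c$. It is positive on the connected component of $c$ and vanishes elsewhere, and
\begin{equation}\label{green}
g_c(c')=g_{c'}(c),\qquad \sum_{c\mid c_0}g_c=-\log|t|,\qquad g_c=\frac NM\,g_{\bar c}.
\end{equation}
Here $\bar c$ is the image of $c$ in $X_N$. The last identity holds because $Z(c_0)$ arises from the corresponding covering of level $N$ by the base change $t\mapsto t^{M/N}$. We define
\[
\cE_v(D)=\sum_{\{c,c'\}}g_c(c')\,(n_c-n_{c'})^2\geq0,
\]
where $\{c,c'\}$ runs through the pairs of distinct cusps with the same image in $X(M)$. By \eqref{green}, the function $\sum_{c'\mid c_0}n_{c'}g_{c'}$ equals $-n_c\log|t_c|+b_c^0+o(1)$ near $c$, where
\begin{equation}\label{regularized}
b_c^0=\sum_{c'\mid c_0,\ c'\neq c}g_c(c')(n_{c'}-n_c),\qquad\text{so that}\qquad -\sum_c n_cb_c^0=\cE_v(D).
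\end{equation}

\begin{Theorem}[\cite{cdt}, Theorem 1.0.1]\label{ubd}
Let $\psi\in\Z[[q^{1/N}]]$ be a holomorphic function on $\HH$ which is modular of integral weight for a subgroup of finite index in $\SL_2(\Z)$ and meromorphic at the cusps. Then $\psi$ is modular for a congruence subgroup.
\end{Theorem}

\begin{Proposition}\label{positivity}
There is a constant $c_1>0$ such that $\sum_{p\leq\infty}\cE_p(D)\geq c_1\|D_\infty\|^2$ whenever the push-forward of $D_\infty$ to $X(M)$ vanishes.
\end{Proposition}

\begin{proof}
Join two cusps $c,c'$ of $X_N$ in the same fibre over $X(N)$ if $g_c(c')>0$ at some place. This then holds on a set of places of positive measure. Since $\|D_\infty\|^2=\frac1M\sum n_c^2$, the last identity in \eqref{green} shows that it suffices to prove that every fibre is a connected graph. As $G_N$ acts transitively on the cusps, we only consider the fibre of the cusp $c$ given by the embedding of $F$ into the Puiseux series. The group $A$ acts simply transitively on this fibre and preserves the graph. Hence the component of $c$ is $A_0c$ for a subgroup $A_0\subset A$.

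Let $\phi\in F^{A_0}$ be integral over $\Z[j]$. Such elements generate the field $F^{A_0}$. At each place $v$, the stabilizer of the component of $Z(c_0)$ containing $c$ lies in $A_0$. Therefore $\phi$ descends from this component to an analytic function on the punctured disc. In other words, its expansion in $t=q^{1/N}$ converges for $0<|t|_v<1$, at every place $v$. For finite $v$, integrality over $\Z[j]$ gives $|\phi|_v\leq|t|_v^{-m}$ for some $m$. Letting $|t|_v\to1$, we find that the coefficients of $\phi$ are algebraic integers. They lie in a number field $k$, because $\phi$ is algebraic over $\Q(j)$.

We pass to rational coefficients by the usual trace argument. For an integer $\alpha\in k$ let $\psi\in\Z((t))$ be the coefficientwise trace of $\alpha\phi$. It is integral over $\Z[j]$, and it is holomorphic on $\HH$ by the convergence at the infinite places. Its translates under $\SL_2(\Z)$ are roots of one monic polynomial over $\Z[j]$. Hence $\psi$ is invariant under a subgroup of finite index and meromorphic at the cusps. Theorem~\ref{ubd}, applied to the product of $\psi$ with a power of the discriminant function, shows that $\psi\in K$. Since $\phi$ is a $k$-linear combination of such traces, we get $\phi\in F\cap K=K_N$. Thus $A_0=A$.
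\end{proof}

\section{Monodromy at the finite places}\label{section monodromy}

Let $v\mid p$ be finite. The points of type $2$ of the Berkovich $j$-line are the Gauss points of closed discs, and we let $\eta$ be the Gauss point of $|j|\leq1$. A point of the tower is a compatible system of points of the curves $X_M^\an$. It determines an elliptic curve with a basis of its Tate module. If the reduction of this curve is ordinary or multiplicative, then the Tate module of its formal group is a line in $\Z_p^2$, which we call the multiplicative line. It is constant along paths in the tower on which the reduction is of this kind.

\begin{Lemma}\label{monodromy}
Let $\xi$ be a point of type $2$ of the $j$-line, and let $\cD\subset\cG(N)$ be the stabilizer of a point of the tower above $\xi$.
\begin{enumerate}
\item If $\xi=\eta$, then $\cD\supset H(\ell^k)$ whenever $\ell\neq p$ and $\ell^k$ exceeds a bound depending only on $F$.
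\item Let $\xi$ be the Gauss point of a disc $|j-s|\leq\rho<1$ which is not supersingular. Then $\cD\supset U_\lambda^m$ for some $m$ depending only on $\xi$, where $\lambda$ is the multiplicative line. If $p\nmid dN$, $|s|\leq1$ and $\rho=p^{-1/2}$, we can take $m=0$.
\item If $\xi$ lies in a supersingular residue disc, then $\cD\supset H(p^k)$ for all $k$ exceeding a bound depending only on $\xi$.
\item Let $p\nmid 6dN$. Every supersingular residue disc contains a closed disc with radius in $[p^{-3},p^{-1/2}]$ whose Gauss point satisfies $\cD\supset\SL_2(\Z_p)$. It contains the $j$-invariants of all lifts of the supersingular curve to $W=W(\overline\F_p)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
If $\sigma\in\cG(N)$ fixes the image of our point in the tower of the curves $X(M)$, then $(a,\sigma)$ fixes the point itself for some $a\in A$, so $\sigma^d\in\cD$. The $d$-th powers in an open subgroup of $\SL_2(\Z_\ell)$ generate an open subgroup. Those in $U_\lambda$ and in $\SL_2(\Z_\ell)$ generate the whole group if $\ell\nmid d$. Hence it suffices to consider the tower of the $X(M)$. Note that all its points above $\xi$ are conjugate.

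(1) For $M=p^aM'$ with $p\nmid M'$, the points of $X(M)^\an$ above $\eta$ correspond to the irreducible components of the Katz--Mazur model modulo $p$. These are indexed by $\PP^1(\Z/p^a\Z)$, see \cite{katzmazur}, Theorem~13.7.6. So they are fixed by $\SL_2(\Z_\ell)$ for $\ell\neq p$.

In the other cases we lift $\xi$ to the universal deformation disc of the reduction, or to the disc of Tate parameters. The completed residue field $L$ of the lift is the completion of $\C_v(z)$ for the Gauss norm, and it carries an elliptic curve $E$. The stabilizer contains the image of $\Gal(\overline L/L)$ acting on the torsion of $E$. If $E$ has good reduction, its torsion of order prime to $p$ is rational over $L$, because the reduction is defined over $\overline\F_p$.

(2) The Serre--Tate parameter \cite{katz}, or the Tate parameter, of $E$ has the form $q_0(1+bz)$ with $q_0,b\in\C_v^\times$ and $|b|<1$. It has roots in $L$ of all orders prime to $p$. So in both cases the Galois group acts only on $T_pE$, namely through $U_\lambda$ by the Kummer character of $1+bz$. If $1+bz=y^{p^{m+1}}$ with $y\in L$, then logarithmic differentiation gives $|b|\leq|p|^{m+1}$, since $d/dz$ has norm at most $1$ on $L$. Hence the image contains $U_\lambda^m$ as soon as $|b|>|p|^{m+1}$. In the ordinary case $|b|\geq\rho$ by the Schwarz lemma, which gives the last claim.

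(3) We adapt Serre's argument for formal groups \cite{serrepdiv}. Write the deformation ring as $W[[x]]$ and our point as $x=a+bz$, with $a,b$ in a finite extension $k_0$ of $W[1/p]$. Then $E$ is defined over the discretely valued completion $L_0$ of $k_0(z)$. Let $\mathfrak g_0$ and $\mathfrak g$ be the Lie algebras of the Galois images on $T_pE$ over $L_0$ and over $L$. Since $L$ is the completion of $L_0\overline k_0$, the algebra $\mathfrak g$ is an ideal of $\mathfrak g_0$, and it lies in $\mathfrak{sl}_2$. We have to show that $\mathfrak g=\mathfrak{sl}_2$.

By the Newton polygon of $[p]$, a point of order $p^n$ has valuation $O(p^{-2n})$ in the formal group, so its degree over $L_0$ is $\gg p^{2n}$. Thus no open subgroup of the Galois group stabilizes a line, and $\mathfrak g_0$ acts irreducibly. It therefore contains $\mathfrak{sl}_2$ or lies in a quadratic field. In the second case Tate's theorem (\cite{tate}, Theorem~4) gives a non-scalar endomorphism of $E[p^\infty]$ over a finite extension of $L_0$. But the locus to which a non-scalar endomorphism lifts is a proper closed formal subscheme of the deformation space \cite{grosslift}, and no non-zero element of $W[[x]]$ vanishes at $a+bz$. So $\mathfrak g_0\supset\mathfrak{sl}_2$, and it remains to show that $\mathfrak g\neq0$.

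The modular curve of infinite level at $p$ is perfectoid (\cite{scholzetorsion}, Theorem~3.1.2), so its completed residue fields are perfectoid fields (\cite{scholze}, Corollary~6.7) and have perfect residue fields. If $\mathfrak g=0$, one of them would be a finite extension of $L$. Its residue field would be finite over $\overline\F_p(z)$, hence not perfect.

(4) This is the computation behind the Drinfeld curves in the stable reduction of $X(p)$, compare \cite{bouwwewers}. Choose $x$ to be a lift of the Hasse invariant. Then $[p](X)=pX+xX^p+uX^{p^2}$ with a unit $u$, up to terms divisible by $pX^2$, $xX^{p+1}$ or $X^{p^2+1}$. Let $\varpi^{p^2-1}=p$ and consider the point $x=\varpi^{p^2-p}z$. The series $[p](\varpi Y)/(p\varpi)$ reduces to the separable polynomial $Y+zY^p+\bar uY^{p^2}$, whose roots correspond to the points of $E[p]$. Its non-zero roots are given by
\[
z=-(1+\bar uY^{p^2-1})/Y^{p-1}.
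\]
This rational function has degree $p^2-1$ and a pole of order $p^2-p$. Hence the Galois image in $\SL_2(\F_p)$ is transitive on the non-zero vectors and has order divisible by $p$, so it equals $\SL_2(\F_p)$. As $p\geq5$, the image on $T_pE$ is $\SL_2(\Z_p)$, by \cite{serre}, IV.3.4, Lemma~3. The disc $|x|\leq p^{-p/(p+1)}$ contains all $W$-valued points. The map from the deformation disc onto the residue disc is finite of degree at most $3$, which gives the bounds for the radius of the image.
\end{proof}

For each $s\in S\setminus\{\infty\}$ we fix a $\Qb$-point $\tilde x_s$ of the tower above $s$, with elliptic curve $E_s$. If $E_s$ is not supersingular at $v$, we let $\lambda_v$ be the multiplicative line of $\tilde x_s$.

\begin{Lemma}\label{two lines}
The places $v\mid\ell$ at which $E_s$ is not supersingular can be partitioned into finitely many open sets with the following property. For two independent random places $v,v'$ in one of these sets, the lines $\lambda_v,\lambda_{v'}$ are distinct modulo $\ell^a$ with probability at least $1/3$. Here $a$ depends only on $\ell$ and $s$, and $a=1$ for large $\ell$.
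\end{Lemma}

\begin{proof}
It suffices to find a partition such that in each set every line, and for large $\ell$ every line modulo $\ell$, occurs with probability at most $1/2$. If $E_s$ has complex multiplication, there are such places only if $\ell$ splits in the CM field. Then $\lambda_v$ is one of the two eigenlines, according to the prime below $v$. Each occurs with probability $1/2$, and they are distinct modulo $\ell$ for large $\ell$.

Otherwise let $E_s$ be defined over a number field $k$, and take the orbits of $\Gal(\Qb/k)$. We have $\lambda_{\sigma v}=\sigma\lambda_v$. By \cite{serre}, IV.2.1, this group stabilizes no line in $T_\ell E_s$, and for large $\ell$ no line in $E_s[\ell]$. This gives the claim.
\end{proof}

\section{Proof of Theorem \ref{height theorem}}\label{section height proof}

Until the end of Section~\ref{subsection finite}, $D$ is an $\ell^k$-new real divisor supported on $S_M$. Its part above $s\in S$ is denoted by $D_s$ and is again new. We estimate $h_p(D)$ for $p=\infty$, for finite $p\neq\ell$, and for $p=\ell$.

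\subsection{The infinite place}

\begin{Proposition}\label{infinite place}
For every $\varepsilon>0$ there is a constant $C_\infty$ such that, if $\ell^k$ is sufficiently large,
\[
h_\infty(D)\geq\cE_\infty(D)-\varepsilon\|D_\infty\|^2-C_\infty\|\Df\|\,\|D\|.
\]
\end{Proposition}

\begin{proof}
Fix $v\mid\infty$. We approximate the potential $f$ of $D$ by an explicit function $f_1+f_2$. Let $\Delta=y^2(\partial_x^2+\partial_y^2)$ be the hyperbolic Laplacian.

Put $\tilde Z=\HH\times_{X(N)}X_N$, so that $\Gamma(M)\backslash\tilde Z$ is the complement of the cusps in $X_M(\C)$. For $\kappa=\gamma\infty\in\PP^1(\Q)$ with $\gamma\in\SL_2(\Z)$ let $y_\kappa=\operatorname{Im}(\gamma^{-1}z)$. Consider the pairs $\beta=(\kappa,c)$, where $c$ is a cusp of $X_N$ above the cusp of $X(N)$ represented by $\kappa$. The group $\Gamma(N)$ acts on these pairs, and the $\Gamma(M)$-orbits are the cusps of $X_M$. Put $\alpha(\beta)=n_\beta/M$. For fixed $\beta$, the function $\gamma\mapsto\alpha(\gamma\beta)$ on $\Gamma(N)/\Gamma(M)=\cG(N)/\cG(M)$ is new and right invariant under the stabilizer $\Gamma(N)_\kappa$. It satisfies
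\begin{equation}\label{alpha}
\sum_{\gamma\in\Gamma(N)/\Gamma(M)}\alpha(\gamma\beta)^2\leq\|D_\infty\|^2 .
\end{equation}
Let $g_\beta$ be the pull-back of $Ng_c$ from $\Gamma(N)_\kappa\backslash\tilde Z$ to $\tilde Z$. It is harmonic, and $0\leq g_\beta\leq2\pi y_\kappa$. Fix a smooth function $\chi$ which vanishes on $(0,1]$ and equals $1$ on $[2,\infty)$. For $0<\delta<1$ we define
\[
\psi_\beta=\chi(y_\kappa/\delta)\,g_\beta,\qquad \varphi_\beta=\Delta\psi_\beta,\qquad f_1=\sum_\beta\alpha(\beta)\psi_\beta .
\]
The sum is locally finite and $\Gamma(M)$-invariant. Since $y_\kappa y_{\kappa'}\leq1$ for $\kappa\neq\kappa'$, it agrees with $\sum_{c\mid c_0}n_cg_c$ near the cusps above $c_0$.

The function $\varphi_\beta$ is supported on the strip $\delta\leq y_\kappa\leq2\delta$. Modulo $\Gamma(N)_\kappa$, this strip has Euclidean area $O(\delta)$. We have $g_\beta=O(\delta)$ on a strip three times as wide, so by Caccioppoli's inequality the Dirichlet integral of $g_\beta$ over the strip is $O(\delta)$. From
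\[
\varphi_\beta=y_\kappa^2\bigl(\delta^{-2}\chi''g_\beta+2\delta^{-1}\chi'\,\partial g_\beta/\partial y_\kappa\bigr)
\]
we conclude that the integrals of $\varphi_\beta^2$ and $\psi_\beta^2$ over the strip with respect to $\mu$ are $O(\delta)$.

Let $\mathcal F\subset\tilde Z$ be the preimage of a standard fundamental domain for $\Gamma(N)$. For $\theta=\varphi$ or $\theta=\psi$ we have
\[
\Bigl(\Delta f_1,\sum_{\beta'}\alpha(\beta')\theta_{\beta'}\Bigr)
=\sum_{\beta,\beta'}\Bigl(\int_{\mathcal F}\varphi_\beta\theta_{\beta'}\,d\mu\Bigr)\sum_{\gamma\in\Gamma(N)/\Gamma(M)}\alpha(\gamma\beta)\alpha(\gamma\beta').
\]
Only finitely many pairs $(\beta,\beta')$ contribute, and these pairs and their integrals depend on $\delta$ but not on $M$. By unfolding and \eqref{alpha}, the terms with $\kappa=\kappa'$ add up to $O(\delta)\|D_\infty\|^2$. For $\kappa\neq\kappa'$ we apply Lemma~\ref{mixing} to the lines defined by $\kappa$ and $\kappa'$, with $m=\operatorname{ord}_\ell(N)$. They are distinct modulo $\ell$ for almost all $\ell$. So the sum over $\gamma$ is $o(1)\|D_\infty\|^2$ as $\ell^k\to\infty$. Hence there is a constant $C$, independent of $\delta$, such that
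\begin{equation}\label{f1}
\|\Delta f_1\|^2+|(\Delta f_1,f_1)|\leq C\delta\|D_\infty\|^2
\end{equation}
once $\ell^k$ is large in terms of $\delta$. Further, \eqref{alpha} gives
\begin{equation}\label{f1 compact}
\sum_{\gamma\in\Gamma(N)/\Gamma(M)}f_1(\gamma z)^2=O_\delta\bigl(\|D_\infty\|^2\bigr),
\end{equation}
uniformly for $z$ in compact subsets of $\tilde Z$.

Around the points $s\in S\setminus\{\infty\}$ we choose disjoint discs containing no branch value of $X_N\to\PP^1$ other than $s$. Each component of their preimage in $X_M$ contains exactly one point $x\in S_M$. On this component let $f_2$ be $-(n_x/e_x)\log|j-s|$ times a fixed cut-off function of $j$ which equals $1$ near $s$. Extend $f_2$ by $0$. With the Laplacian taken away from $S_M$, we have $\|f_2\|+\|\Delta f_2\|=O(\|\Df\|)$.

Put $r=\Delta(f_1+f_2)$. The functions $f_1$ and $f_2$ are new, and we choose the additive constant in $f$ so that $f$ is new. Then $f_3=f-f_1-f_2$ is a smooth new function on $X_M(\C)$ with $\Delta f_3=-r$. By Lemma~\ref{gap},
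\[
(r,f_3)=\|\nabla f_3\|^2=O(\|r\|^2).
\]
Let $b_x^0$ be the constant term of $f_1+f_2$ at $x\in S_M$. It is given by \eqref{regularized} at the cusps and equals $f_1(x)$ at the other points. Green's formula gives $(r,f)=2\pi\sum_xn_x(b_x-b_x^0)$. Therefore
\[
h_v(D)=\cE_v(D)-\sum_{j(x)\neq\infty}n_xf_1(x)-\frac1{2\pi}(r,f_1+f_2)-\frac1{2\pi}(r,f_3).
\]
By \eqref{f1} and \eqref{f1 compact}, the last three terms are $O(\delta\|D_\infty\|^2)+O_\delta(\|\Df\|\|D\|)$. It remains to choose $\delta$ small.
\end{proof}

\subsection{The finite places}\label{subsection finite}
Let $v\mid p$ be finite. A \emph{flow} is a real linear combination $J$ of oriented segments of finite length in $X_M^\an$. We view it as a piecewise constant $1$-form on a metric graph and write $\|J\|$ for its $L^2$-norm. Its boundary $\partial J$ is a finite linear combination of points, which we call a \emph{charge}. For a charge $\omega$ we put $\|\omega\|^2=\sum_y\omega(y)^2/e_y$, where $e_y$ is the order of the stabilizer of $y$ in $G_M$, that is, the local degree of $j$.

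Let $R$ be very large in terms of $M$ and all other data. For $x\in S_M$ let $x_R$ be the point on the ray to $x$ at which $|t_x|^{e_x}=\exp(-R)$, and put $D_R=\sum n_x[x_R]$. We use the following form of Thomson's principle for electrical networks.

\begin{Lemma}\label{thomson}
If $\partial J=D_R$, then $h_v(D)\geq R\|D\|^2-\|J\|^2$.
\end{Lemma}

\begin{proof}
Take a skeleton containing the support of $J$ and the rays to $S_M$, and cut the rays at the points $x_R$. On the resulting graph, the gradient $\nabla f$ of the potential is a flow with boundary $D_R$. Hence
\[
\langle J,\nabla f\rangle=\|\nabla f\|^2=\sum_xn_xf(x_R)=R\|D\|^2-h_v(D).
\]
The Cauchy--Schwarz inequality gives $\|\nabla f\|\leq\|J\|$.
\end{proof}

Flows can be lifted from the $j$-line. Let $I$ be a segment of length $|I|$ in the $j$-line, let $\tilde I$ be a lift of $I$ to $X_M^\an$, and let $w:G_M\to\R$, with $\|w\|^2=\sum_\sigma w(\sigma)^2$. On an edge whose stabilizer has order $e$, the map $j$ multiplies lengths by $e$. So the Cauchy--Schwarz inequality gives
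\begin{equation}\label{transport}
\Bigl\|\sum_{\sigma\in G_M}w(\sigma)\,\sigma\tilde I\Bigr\|^2\leq|I|\,\|w\|^2 .
\end{equation}
We call this flow the transport of $w$ along $\tilde I$. At an endpoint $y$ of $\tilde I$ its boundary is $\pm\sum_\sigma w(\sigma)[\sigma y]$. This charge has norm at most $\|w\|$, and it is new if $w$ is new. Conversely, every charge $\omega$ on the fibre through $y$ arises from the function $w(\sigma)=\omega(\sigma y)/e_y$, which has norm $\|\omega\|$. A new charge vanishes if its support is fixed pointwise by $H(\ell^k)$.

\begin{Proposition}\label{other primes}
There are constants $C_p\geq0$, almost all equal to $0$, such that for sufficiently large $\ell^k$ and all finite $p\neq\ell$ we have
\[
h_p(D)\geq\cE_p(D)-C_p\|\Df\|\,\|D\|.
\]
\end{Proposition}

\begin{proof}
The construction of the flow will not use that $p\neq\ell$. Extend the functions $g_c$ by $0$ to $X_M^\an$, so that $M\sum_cg_c=\log^+|j|$. Put $\Phi=\sum_cn_cg_c$, and let $J_\infty$ be its gradient, cut at the points $c_R$. Then $\partial J_\infty=(D_\infty)_R-\omega_\infty$ with a new charge $\omega_\infty$ above $\eta$. Since $\Phi$ vanishes above $\eta$, equation \eqref{regularized} gives
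\[
\|J_\infty\|^2=\sum_cn_c\Phi(c_R)=R\|D_\infty\|^2-\cE_v(D).
\]
For $y$ above $\eta$ let $m_c(y)\geq0$ be the sum of the outgoing slopes of $g_c$ at $y$. We have $\sum_ym_c(y)=1$, $M\sum_cm_c(y)=e_y$ and $\omega_\infty(y)=\sum_cn_cm_c(y)$. By the Cauchy--Schwarz inequality, $\|\omega_\infty\|\leq\|D_\infty\|$. In the same way, the identities $\sum_{j(x)=s}e_xg_c(x)=\log^+|s|=M\sum_cg_c(x)$ give
\begin{equation}\label{Phi}
\sum_{j(x)=s}e_x\Phi(x)^2\leq(\log^+|s|)^2\,\|D_\infty\|^2\qquad(s\in S,\ s\neq\infty).
\end{equation}

For $s\neq\infty$ let $x_s\in X_M$ be the image of $\tilde x_s$, and let $w_s$ be the function on $G_M$ which corresponds to $D_s$ and $x_s$. Lift the path from $\eta$ to $s$ to a path in the tower ending at $\tilde x_s$. Let $\tilde I_s$ be its image in $X_M^\an$, cut at $(x_s)_R$. It lies above a segment of length $R+2\log^+|s|$. Let $J_s$ be the transport of $w_s$ along $\tilde I_s$, and put $J=\sum_{s\in S}J_s$. Then
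\begin{equation}\label{boundary}
\partial J=D_R-\omega,\qquad\|\omega\|^2\leq\#S\cdot\|D\|^2,
\end{equation}
where $\omega$ is a new charge above $\eta$.

We have $\langle J_\infty,J_s\rangle=\sum_{j(x)=s}n_x\Phi(x)$, which by \eqref{Phi} is at most $\log^+|s|\,\|D_\infty\|\|D_s\|$ in absolute value. For distinct finite $s,s'$, the estimate \eqref{transport} bounds $|\langle J_s,J_{s'}\rangle|$ by $\|D_s\|\|D_{s'}\|$ times the length of the common part of the paths from $\eta$ to $s$ and to $s'$. Altogether,
\begin{equation}\label{energy}
\|J\|^2\leq R\|D\|^2-\cE_v(D)+C_p\|\Df\|\,\|D\|,
\end{equation}
where $C_p=0$ if the points of $S$ have distinct reductions at all $v\mid p$.

If $p\neq\ell$, then $\omega=0$ by Lemma~\ref{monodromy}(1), and Lemma~\ref{thomson} finishes the proof.
\end{proof}

\begin{Proposition}\label{prime ell}
For all $\varepsilon,\Lambda>0$ and sufficiently large $\ell^k$ we have
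\[
h_\ell(D)\geq\cE_\ell(D)-\varepsilon\|D_\infty\|^2+\Lambda\|\Df\|^2 .
\]
\end{Proposition}

\begin{proof}
Let $v\mid\ell$. We modify the flow $J$ of the last proof. For $s\neq\infty$ we will choose a disc $|j-s|\leq\rho_s<1$. Let $y_s$ be the point of $\tilde I_s$ above its Gauss point, and let $\Pi_s$ be the orthogonal projection onto the functions on $G_M$ which are right invariant under the stabilizer of $y_s$. We transport $w_s$ along the part of $\tilde I_s$ between $y_s$ and $(x_s)_R$, but only $\Pi_sw_s$ along the remaining part. The functions $w_s$ and $\Pi_sw_s$ define the same charge on the fibre through $y_s$, and both are new. Hence the modified flow $J$ still satisfies \eqref{boundary}. The bounds for the mixed terms are unchanged, and \eqref{energy} improves to
\begin{equation}\label{better energy}
\|J\|^2\leq R\|D\|^2-\cE_v(D)+C_\ell\|\Df\|\,\|D\|-\sum_{s\neq\infty}\log(1/\rho_s)\,\|w_s-\Pi_sw_s\|^2 .
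\end{equation}
We choose the discs in one of two ways.
\begin{enumerate}
\item[(a)] If $\ell$ is large, we take the disc of Lemma~\ref{monodromy}(4) when $E_s$ is supersingular at $v$, and $\rho_s=\ell^{-1/2}$ otherwise. The former disc contains $s$, because $E_s$ has good reduction over a number field unramified at $\ell$.
\item[(b)] If $\ell$ is fixed and $k$ is large, we take a fixed radius $\rho_s=\rho\in\ell^{\Q}$.
\end{enumerate}
We claim that in both cases
\begin{equation}\label{mean}
\text{the mean of }\|w_s-\Pi_sw_s\|^2\text{ over }v\mid\ell\text{ is at least }\tfrac1{48}\|D_s\|^2 .
\end{equation}
Note that $w_s$ does not depend on $v$. At the supersingular places we have $\Pi_sw_s=0$ by Lemma~\ref{monodromy}(3) and (4). At the other places let $P_v$ be the average over right translations by $U^m_{\lambda_v}$, with $m$ as in Lemma~\ref{monodromy}(2). Then $\|w_s-\Pi_sw_s\|\geq\|w_s-P_vw_s\|$. For two random places $v,v'$ as in Lemma~\ref{two lines}, Lemma~\ref{mixing} shows that $\|P_vP_{v'}w_s\|\leq\frac12\|w_s\|$ with probability at least $1/3$. In this event
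\[
\|w_s-P_vw_s\|+\|w_s-P_{v'}w_s\|\geq\|w_s-P_vP_{v'}w_s\|\geq\tfrac12\|w_s\|,
\]
so the sum of the two squares is at least $\frac18\|w_s\|^2$. This proves \eqref{mean}.

It remains to remove the charge $\omega$. In case (a) we have $C_\ell=0$, and there are $n\geq\ell/13$ supersingular residue discs which do not meet $S$. Into each of them we transport the charge $\omega/n$, from the fibre above $\eta$ to the fibre above the point of Lemma~\ref{monodromy}(4). There the charge vanishes, since it is new. This gives a flow $J'$ with $\partial J'=\omega$, which is orthogonal to $J$ and satisfies $\|J'\|^2\leq3\log\ell\cdot\|\omega\|^2/n$. We apply Lemma~\ref{thomson} to $J+J'$ and use \eqref{better energy} and \eqref{mean} to obtain
\[
h_\ell(D)\geq\cE_\ell(D)+\frac{\log\ell}{96}\|\Df\|^2-\frac{39\,\#S\log\ell}{\ell}\|D\|^2 .
\]
This proves the proposition for all $k\geq 1$ and all $\ell$ above a bound depending on $\varepsilon$ and $\Lambda$.

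For each of the finitely many remaining primes we are in case (b). We transport $\omega$ along a segment of small length $\delta$ from $\eta$ to a point of type $2$ in a supersingular residue disc. For large $k$ the charge vanishes there by Lemma~\ref{monodromy}(3). The resulting flow $J'$ is orthogonal to $J_\infty$, and \eqref{transport} gives $\|J+J'\|^2\leq\|J\|^2+3\delta\,\#S\,\|D\|^2$. Hence
\[
h_\ell(D)\geq\cE_\ell(D)-3\delta\,\#S\,\|D\|^2-C_\ell\|\Df\|\,\|D\|+\frac{\log(1/\rho)}{48}\|\Df\|^2 .
\]
The constant $C_\ell$ does not depend on $\rho$. We choose first $\delta$ small, then $\rho$ small, and finally $k$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{height theorem}]
First let $D$ be $\ell^k$-new, and suppose that the push-forward of $D_\infty$ to $X(M)$ vanishes. Take $\varepsilon=c_1/8$ and put $C=\sum_{p\leq\infty}C_p$. For large $\ell^k$, formula \eqref{neron} and Propositions~\ref{positivity}, \ref{infinite place}, \ref{other primes} and \ref{prime ell} give
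\[
\hat h(D)\geq\tfrac34c_1\|D_\infty\|^2-C\|\Df\|\,\|D\|+\Lambda\|\Df\|^2 .
\]
We have $C\|\Df\|\|D\|\leq\frac{c_1}4\|D\|^2+\frac{C^2}{c_1}\|\Df\|^2$. With $\Lambda=c_1+C^2/c_1$ we obtain $\hat h(D)\geq\frac{c_1}2\|D\|^2$ whenever $\ell^k>B$, for a suitable integer $B\geq N$.

Let $M_0$ be the least common multiple of $1,\dots,B$. For each prime $\ell$ let $\ell^{k(\ell)}$ be its least power exceeding $B$, so that $\cG(M_0)=\prod_\ell H(\ell^{k(\ell)})$. Let $D$ be as in the theorem. Let $\ell_1,\dots,\ell_r$ be the primes dividing $M$, and let $P_i$ be the average over $H(\ell_i^{k(\ell_i)})$. These are commuting projections, and $P_1\cdots P_rD=0$ by assumption. Hence
\[
D=\sum_{i=1}^rD^{(i)},\qquad D^{(i)}=(1-P_i)P_{i-1}\cdots P_1D .
\]
The divisor $D^{(i)}$ is $\ell_i^{k(\ell_i)}$-new, and the push-forward of its cuspidal part to $X(M)$ vanishes. The decomposition is orthogonal for both $\hat h$ and $\|\cdot\|^2$, since these quadratic forms are $G_M$-invariant. Summing the inequalities for the $D^{(i)}$ proves the theorem with $c=c_1/2$.
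\end{proof}

\section{Proof of Theorem \ref{unit theorem} and its corollaries}\label{section unit proof}

\begin{proof}[Proof of Theorem \ref{unit theorem}]
Let $u\in U_S(FK)$, say $u\in F_M$ with $M_0\mid M$. Let $D'$ be the average of $\dv(u)$ over $\cG(M_0)$. Let $D''$ be the average over $A$ of the cuspidal part of $\dv(u)-D'$. A multiple of $D'$ is the divisor of the norm of $u$ to $F_{M_0}$. The divisor $D''$ is the pull-back of a rational cuspidal divisor of degree $0$ on $X(M)$, so by the Manin--Drinfeld theorem a multiple of $D''$ is principal as well. Thus $D=\dv(u)-D'-D''$ has height $0$. It satisfies the hypotheses of Theorem~\ref{height theorem}, and we conclude that
\[
\dv(u)=D'+D''.
\]

In particular, the non-cuspidal part of $\dv(u)$ is invariant under $\cG(M_0)$. Since $X_M\to X_{M_0}$ is unramified away from the cusps, it descends to an integral divisor on $X_{M_0}$. Moreover, for $a\in A$ the function $u_a=a(u)/u$ has the $\cG(M_0)$-invariant divisor $aD'-D'$. So $\cG(M_0)$ acts on $u_a$ through a continuous character. The abelianization of $\cG(M_0)$ is finite, of order $m$, say, because $\SL_2(\Z_\ell)$ is perfect for $\ell\geq5$ and every open subgroup of $\SL_2(\Z_\ell)$ has finite abelianization. Hence $u_a^m\in F_{M_0}$.

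We obtain a homomorphism
\[
u\longmapsto\bigl(\dv(u)_{\mathrm{fin}},\ (\dv(u_a^m))_{a\in A}\bigr)
\]
from $U_S(FK)$ to the direct sum of $d+1$ copies of the group of integral divisors on $S_{M_0}$. Its image is finitely generated. If $u$ lies in its kernel, then $\dv(u)$ is cuspidal and $a\mapsto u_a$ is a character $A\to\Qb^\times$. This character is trivial if and only if $u\in U(K)$. So $U(K)$ has finite index in the kernel, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{rank corollary}]
Here $F$ and $M$ are arbitrary. Let $U_M$ be the group of functions on $X_M$ with divisor supported on $S_M$. The rank in question is $\#S_M-1-\operatorname{rank}(U_M/\Qb^\times)$. By the Manin--Drinfeld theorem, $(U_M\cap U(K))/\Qb^\times$ has rank $c_M-1$. The group $U_M/(U_M\cap U(K))$ embeds into $U_S(FK)/U(K)$, so its rank $r_M$ is bounded.
\end{proof}

\begin{proof}[Proof of Corollary \ref{noncongruence corollary}]
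Let $F$ be the field of modular functions for $\Gamma$ with algebraic Fourier coefficients, and let $S=\{\infty\}$. Then $X_M$ is the modular curve of $\Gamma_M$. If all cusp widths of $\Gamma$ divide $M$, then $\Gamma^c\supset\Gamma(M)$ by Wohlfahrt's theorem \cite{wohlfahrt}. Hence $F_M\cap K=K_M$, and $X_M\to X(M)$ has degree $[\Gamma^c:\Gamma]$ and is unramified at the cusps. So (1) follows from Corollary~\ref{rank corollary}.

An Eisenstein series $E$ of weight $2$ with rational constant terms is determined by the residue divisor of $2\pi iE(z)\,dz$, which is a rational cuspidal divisor of degree $0$. Using a transcendence theorem of Waldschmidt, Scholl \cite{scholl} proved that $E$ has algebraic Fourier coefficients if and only if a multiple of this divisor is principal. Therefore logarithmic differentiation identifies the space in (2) with $(U_S(FK)/\Qb^\times)\otimes\Q$, and the congruence Eisenstein series in it with $(U(K)/\Qb^\times)\otimes\Q$. Now (2) follows from Theorem~\ref{unit theorem}.
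\end{proof}

\end{document}
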